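\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[subsection]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{notations}[teo]{}
\newtheorem{defin}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[teo]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
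\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\y}{\underline y}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}

\title[Sections over the algebraic integers]{Sections of rationally connected fibrations and Borel reductions over the ring of algebraic integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth projective family of separably rationally connected varieties over a smooth affine curve over the ring of all algebraic integers has a section. We also show that the theorems of Drinfeld--Simpson on principal bundles hold globally over this ring.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

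A proper family of separably rationally connected varieties over a smooth curve over an algebraically closed field has a section. This was proved by Graber--Harris--Starr \cite{GHS} in characteristic zero and by de Jong--Starr \cite{dJS} in general. Moreover, the section can be made to pass through prescribed points of smooth fibers, see \cite{KMM, HT}. For families of flag varieties, the theorem says that a principal bundle under a reductive group $G$ reduces to a Borel subgroup, a fact on which much of the theory of moduli of $G$-bundles rests.

It is natural to ask what happens when the curve varies over a base. Drinfeld--Simpson \cite{DS} proved that a $G$-bundle on a family of smooth projective curves has a Borel reduction \'etale locally on the base. They deduced that, for semisimple $G$, it is trivial away from a section, locally on the base for the flat topology. Their results were extended to non-constant groups in \cite{Hei} and to singular curves in \cite{BF}. Local triviality over a henselian base is studied by Gille--Parimala--Suresh \cite{GPS}, and Bruneaux--Scavia \cite{BS} apply comb smoothing to the local triviality of homogeneous spaces. Rational curves on separably rationally connected schemes over a henselian base are studied by Koll\'ar \cite{Ko04}. All these results are local on the base.

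The aim of this paper is to solve the global problem over the ring $\ov\bbZ$ of all algebraic integers. More generally, we let $R$ be the ring of $S$-integers of a global field $K$, we set $B=\Spec R$, and we work over the integral closure $\ov R$ of $R$ in $\ov K$. In other words, we allow a finite cover of $B$, but no localization.

Our first main result is the arithmetic form of the theorem of Graber--Harris--Starr.

\begin{theoremalpha}\label{T:A}(see Theorem \ref{T:affine})
Let $U$ be a smooth quasi-projective $B$-scheme whose generic fiber is a geometrically connected affine curve. Let $f:Y\to U$ be a smooth projective morphism with separably rationally connected geometric fibers. Then $f$ has a section over $U_{\ov R}$. Its values along finitely many pairwise disjoint points of $U(\ov R)$ can be prescribed arbitrarily.
\end{theoremalpha}

For example, suppose that a cubic form in four variables defines a smooth family of cubic surfaces over $\bbZ[t,1/\Delta]$, where $0\neq\Delta\in\bbZ[t]$. Then it has a zero whose coordinates generate the unit ideal of $\ov\bbZ[t,1/\Delta]$, because this ring has trivial Picard group. Taking $U=\bbA^1_B$ and a constant family, we get the following.

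\begin{theoremalpha}\label{T:B}
Let $Y$ be a smooth projective $B$-scheme with separably rationally connected geometric fibers. For any $y_0,y_1\in Y(\ov R)$ there is a morphism $g:\bbA^1_{\ov R}\to Y_{\ov R}$ with $g(0)=y_0$ and $g(1)=y_1$.
\end{theoremalpha}

These statements depend on the arithmetic of $R$. Theorem \ref{T:B} fails for $Y=\bbP^1$ when $B$ is replaced by a complex affine curve of positive genus (see Remark \ref{R:fail}).

For flag bundles we can also treat projective curves, with singular fibers allowed. This gives global forms of the two theorems of Drinfeld--Simpson.

\begin{theoremalpha}\label{T:C}(see Theorem \ref{T:proj})
Let $X$ be a flat projective $B$-scheme whose generic fiber is a smooth geometrically connected curve, and assume that every fiber of $X\to B$ has a smooth point. Then every torsor on $X$ under a split reductive group admits a reduction to a Borel subgroup over $X_{\ov R}$.
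\end{theoremalpha}

The hypothesis holds if $X$ is semistable, or if $X$ is regular and has a section. In particular, every vector bundle on such an arithmetic surface becomes an iterated extension of line bundles after a finite extension of $R$. For vector bundles on the projective line over a Euclidean domain, this was proved by Hanna \cite{Han}, and no extension is needed there.

\begin{theoremalpha}\label{T:D}(see Theorem \ref{T:triv})
Let $U$ be a smooth affine $B$-scheme whose generic fiber is a geometrically connected curve. Then every torsor on $U_{\ov R}$ under a split semisimple group is trivial.
\end{theoremalpha}

Let us explain the difficulty and the strategy. A section over $\ov K$ exists by \cite{dJS}, and it extends outside finitely many closed points of the arithmetic surface. To remove these points we use the local-global principle of Rumely \cite{Rum} and Moret-Bailly \cite{MB}. This principle applies to a geometrically irreducible variety, whereas the scheme of sections has infinitely many components. So we must find a single component that has a suitable point at every prime.

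For flag bundles, Holla \cite{Hol} proved that the sections of a given, sufficiently positive, degree form an irreducible variety. It is then enough to match the degrees at the various primes. For Theorem \ref{T:A} we have no such result, and we construct the component by smoothing combs, a technique that comes from \cite{KMM, GHS}. At each bad prime, we resolve the indeterminacy and attach rational curves (``teeth'') until the special fiber deforms to a section. As in \cite{Ko04}, a Galois-stable collection of teeth determines a geometrically irreducible component. However, the teeth required at one prime may degenerate at another, where they create new points of indeterminacy. The main observation is that, at each prime $v$, the unwanted teeth can be moved $v$-adically close to a puncture of $U$ without leaving the component (see Lemma \ref{L:hide}).

This last step is the reason why $U_K$ is affine in Theorem \ref{T:A}. We do not know whether Theorem \ref{T:A} holds for projective curves and arbitrary separably rationally connected fibers, nor whether $\bbA^1$ can be replaced by $\bbP^1$ in Theorem \ref{T:B}.

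\subsection*{Notations}

\begin{notations}
We fix a global field $K$ and a finite non-empty set $S$ of places containing the archimedean ones. The symbols $R$, $B$ and $\ov R$ are as above. To \emph{enlarge} $K$ means to replace it by a finite extension, and $R$ by its integral closure there.

For each closed point $v\in B$, we fix a valuation ring $V_v$ of $\ov K$ dominating $\cO_{B,v}$. It is henselian, its residue field $k_v$ is algebraically closed, and it is a filtered union of discrete valuation rings. It defines the \emph{$v$-adic topology} on the $\ov K$-points of a variety.
\end{notations}

\begin{notations}
A smooth projective connected variety $Z$ over an algebraically closed field is \emph{separably rationally connected} (SRC) if there is a morphism $g:\bbP^1\to Z$ with $g^*T_Z$ ample. Flag varieties are SRC, and so are products of SRC varieties. The relative tangent bundle of a smooth morphism $f$ is denoted by $T_f$.
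\end{notations}

\begin{notations}
For a split reductive group $G$, we fix a split maximal torus and a Borel subgroup $T_G\subset B_G\subset G$. The cocharacter lattice of $T_G$ is denoted by $\Lambda$.
\end{notations}

\section{Preliminaries}

\subsection{Rationally connected varieties}

In this subsection we recall the two existence results for curves that we need.

\begin{teo}[\cite{GHS, dJS}]\label{T:GHS}
Let $U$ be a smooth curve over an algebraically closed field. Every smooth projective morphism $Y\to U$ with SRC geometric fibers has a section.
\end{teo}

\begin{lem}\label{L:veryfree}
Let $Z$ be an SRC variety of dimension at least $3$.
\begin{enumerate}[(i)]
\item\label{vf1} Any two points of $Z$ lie on a smooth rational curve.
\item\label{vf2} Let $p\in Z$, let $W\subset Z$ be closed of dimension at most one, and let $\Omega\subset T_pZ$ be a non-empty open subset. There is a closed immersion $g:\bbP^1\to Z$ with $g^*T_Z$ ample, $g(0)=p$, $g'(0)\in\Omega$ and $g(\bbP^1)\cap W\subseteq\{p\}$.
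\end{enumerate}
\end{lem}

\begin{proof}
By \cite[IV.3.9]{Ko96}, any finite subset of $Z$ lies in the image of a morphism $g:\bbP^1\to Z$ with $g^*T_Z$ ample. After composing with a self-map of $\bbP^1$, all the summands of $g^*T_Z$ have degree at least $4$. Take a general deformation of $g$ that keeps the one or two prescribed values. It is a closed immersion by \cite[II.3.14]{Ko96}, and it avoids $W$ away from these values by \cite[II.3.7]{Ko96}. In case \eqref{vf2} its derivative at $0$ is general, because $H^1(\bbP^1,g^*T_Z(-2))=0$.
\end{proof}

\subsection{The local-global principle}

We use the theorem of Rumely \cite{Rum} in the following form.

\begin{teo}[Moret-Bailly {\cite[II, Thm. 1.3]{MB}}]\label{T:MB}
Let $\Sigma$ be a finite set of closed points of $B$. Let $\cM\to B\setminus\Sigma$ be separated, surjective and of finite type, with $\cM$ irreducible and $\cM_K$ smooth and geometrically irreducible. For each $v\in\Sigma$, let $L_v$ be a finite Galois extension of the completion $K_v$, and let $\Omega_v\subseteq\cM(L_v)$ be a non-empty open subset stable under $\Gal(L_v/K_v)$.

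Then there are a finite extension $K'/K$ and a point $x\in\cM(K')$ such that:
\begin{enumerate}[(i)]
\item $x$ extends to the normalization of $B\setminus\Sigma$ in $K'$;
\item for $v\in\Sigma$, every place of $K'$ above $v$ is induced by a $K$-embedding $K'\to L_v$ that sends $x$ into $\Omega_v$.
\end{enumerate}
\end{teo}

The incompleteness hypothesis of \emph{loc. cit.} holds because $S$ is non-empty.

\begin{rmk}\label{R:top}
We will use the following standard properties of the $v$-adic topology.
\begin{enumerate}[(i)]
\item If $M$ is an irreducible variety over $\ov K$, then a non-empty open subset of $M(\ov K)$ is Zariski dense. If $M$ is smooth and defined over $K$, then such a subset contains points that are separable over $K$.
\item If $H$ is a projective $B$-scheme, then the fibers of the reduction map $H(\ov K)=H(V_v)\to H(k_v)$ are open.
\end{enumerate}
\end{rmk}

\subsection{Smooth models along a section}

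The family in Theorem \ref{T:A} may degenerate arbitrarily at the boundary of $U$. The following variant of N\'eron's smoothening process lets us ignore this.

\begin{lem}\label{L:smoothen}
Let $X$ be a regular integral Noetherian scheme, $D\subset X$ an effective Cartier divisor and $U=X\setminus D$. Let $Z\to X$ be projective, and smooth of relative dimension $e$ over $U$. Let $s$ be a section of $Z$ over an open neighborhood $X^\circ$ of $D$. Assume that $s^*\Omega_{Z/X}$ modulo torsion is locally free, and let $\cE$ be its dual.

Then, for all $a\gg0$, the section $s$ lifts to the blow-up $Z_a$ of $Z$ along $s(aD)$. The morphism $Z_a\to X$ is smooth along this lift, and its relative tangent bundle pulls back to $\cE(-aD)$.
\end{lem}

\begin{proof}
We work locally near a point of $s(D)$. Write $X=\Spec A$, $D=\{t=0\}$, $Z=\Spec A[z_1,\ldots,z_N]/J$ and $s=\{z=0\}$. The linear parts of the elements of $J$ form a submodule $M\subseteq A^N$ with $A^N/M=s^*\Omega_{Z/X}$. The torsion of $A^N/M$ is killed by some power $t^b$. After shrinking $X$ and changing coordinates linearly, the saturation of $M$ is spanned by $z_1,\ldots,z_c$, where $c=N-e$. Hence $J$ contains elements
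$$
F_i=t^bz_i+(\text{terms of degree}\geq2),\qquad 1\leq i\leq c.
$$

Let $a>b$. The section lifts to the chart $Z'=\Spec A[z']/J'$ of $Z_a$, where $z=t^az'$ and $J'$ is the $t$-saturation of the ideal generated by $J$. The lift is $\{z'=0\}$. We have $F_i(t^az')=t^{a+b}G_i(z')$, where
$$
G_i=z_i'+(\text{terms of degree}\geq2)\in J'.
$$
The scheme $W=\{G_1=\cdots=G_c=0\}$ contains $Z'$, and it is smooth over $X$ of relative dimension $e$ along the section. In particular, its local rings at points of the section are domains. At the generic point of the section, $Z'$ is also smooth of relative dimension $e$, so it agrees with $W$ there. It follows that $Z'=W$ in a neighborhood of the section.

The conormal bundle of the section in $Z'$ has basis $z'_j=t^{-a}z_j$, for $c<j\leq N$. This proves the last assertion. Finitely many such charts cover $s(D)$, so one bound on $a$ suffices.
\end{proof}

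\section{The Hilbert scheme of broken sections}\label{S:broken}

In this section $k$ is an algebraically closed field. We fix the following data:
\begin{itemize}
\item a projective $k$-scheme $X$ of pure dimension one, possibly non-reduced, and a smooth open subscheme $U\subseteq X$;
\item a smooth quasi-projective morphism $f:\cY\to X$ of relative dimension $e\geq3$, which is proper with SRC fibers over $U$;
\item points $y_1,\ldots,y_n\in\cY(k)$, with $n\geq0$, lying over distinct points of $U$.
\end{itemize}
We adapt the smoothing arguments of \cite{KMM} and \cite[\S2]{GHS} to this setting.

\begin{defin}
A \emph{broken section} is a closed subscheme $\Gamma\subset\cY$, proper over $k$, such that:
\begin{enumerate}[(i)]
\item $\Gamma\to X$ is an isomorphism outside a finite subset of $U$;
\item $\Gamma_U:=\Gamma\cap f^{-1}(U)$ is a nodal curve, and the $y_i$ are smooth points of it;
\item every fiber $E$ of $\Gamma\to X$, with its reduced structure, is connected and has $H^1(E,\cO_E)=0$.
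\end{enumerate}
\end{defin}

A broken section is regularly embedded in $\cY$. Indeed, it is locally either a section of a smooth morphism or a nodal curve in a smooth variety. We write $N_\Gamma$ for its normal bundle and $\y$ for the divisor $y_1+\cdots+y_n$ on $\Gamma$. Since $U$ is normal and the fibers are connected, $f_*\cO_\Gamma=\cO_X$.

By a \emph{node} of $\Gamma$ we always mean a node of $\Gamma_U$. For each node $\nu$ there is a surjection $N_\Gamma\to T^1_\nu$ onto the one-dimensional space of first-order deformations of $\nu$.

\subsection{Flexible broken sections}

The following condition ensures that a broken section deforms to a section.

\begin{defin}
A broken section $\Gamma$ is \emph{flexible} if $H^1(\Gamma,N_\Gamma(-\y))=0$ and, for each node $\nu$ separately, the map $H^0(\Gamma,N_\Gamma(-\y))\to T^1_\nu$ is non-zero.
\end{defin}

Thus a section $s$ through the $y_i$ is flexible if and only if $H^1(X,s^*T_f(-\y))=0$.

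\begin{lem}\label{L:deform}
Suppose that $(\cY\to X,y_1,\ldots,y_n)$ is a geometric fiber of a family over a Noetherian scheme $T$, in which $X$ is flat and projective, $f$ is smooth and quasi-projective, and the $y_i$ are sections. Let $H\to T$ be the Hilbert scheme of proper subschemes of $\cY$ containing the $y_i$. If $\Gamma$ is flexible, then:
\begin{enumerate}[(i)]
\item\label{def1} $H\to T$ is smooth at $[\Gamma]$;
\item\label{def2} a general point of the component of $H_k$ through $[\Gamma]$ is a flexible section.
\end{enumerate}
\end{lem}

\begin{proof}
Part \eqref{def1}: the embedding is regular and $H^1(\Gamma,N_\Gamma)=0$, so the full Hilbert scheme is smooth over $T$ at $[\Gamma]$, see \cite[\S I.2]{Ko96}. Near this point, $H$ is cut out in it by $ne$ equations. Their differentials are the components of the map $H^0(N_\Gamma)\to\bigoplus_iN_\Gamma|_{y_i}$, which is surjective.

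Part \eqref{def2}: let $H_0$ be a small smooth connected neighborhood of $[\Gamma]$ in $H_k$. Let $W\subset X\times H_0$ be the closed subset over which the universal curve does not map isomorphically. By the fibral criterion, $W$ meets $X\times\{[\Gamma]\}$ in a finite subset of $U$. After shrinking $H_0$, we may assume that $W$ is contained in $U\times H_0$ and is finite over $H_0$.

The singular points of the curves $\Gamma_{h,U}$, for $h\in H_0$, lie over $W$. Hence they form a set that is proper over $H_0$, and it suffices to study them near the nodes of $\Gamma$. \'Etale locally at a node $\nu$, the universal curve has equation $ab=\phi_\nu$, where $\phi_\nu$ is a function on the base. The differential of $\phi_\nu$ is the map $H^0(N_\Gamma(-\y))\to T^1_\nu$, so $\phi_\nu\neq0$. Therefore $\Gamma_{h,U}$ is smooth for general $h$.

For such $h$, the curve $\Gamma_h$ is the disjoint union of a section and of some curves contained in fibers. There are none of the latter, because $h^0(\cO_{\Gamma_h})\leq h^0(\cO_\Gamma)=h^0(\cO_X)$. The section is flexible by semicontinuity.
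\end{proof}

\subsection{Attaching teeth}

A \emph{tooth} for $\Gamma$ is a closed immersion $g$ of $\bbP^1$ into a fiber of $f$ over $U$ such that:
\begin{itemize}
\item $g^*T_f$ is globally generated;
\item $g(\bbP^1)$ meets $\Gamma$ only at $p=g(0)$, which is a smooth point of $\Gamma$ different from the $y_i$;
\item the two curves have distinct tangent lines at $p$.
\end{itemize}
Let $I$ be a finite set of pairwise disjoint teeth, with images $E_j$ and attaching points $p_j$. Then $\Gamma_I:=\Gamma\cup\bigcup_{j\in I}E_j$ is again a broken section.

\begin{prop}\label{P:teeth}
Let $\Gamma$ be a broken section.
\begin{enumerate}[(i)]
\item\label{teeth1} If $\Gamma$ is flexible, then so is $\Gamma_I$ for every $I$.
\item\label{teeth2} Assume that
\begin{equation}\label{E:P}
H^1(Z,T_f|_Z)=0\quad\text{for every closed subscheme }Z\subset\Gamma\text{ disjoint from }\Gamma_U.\tag{$*$}
\end{equation}
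Then $\Gamma_I$ is flexible for some $I$.
\end{enumerate}
\end{prop}

Note that \eqref{E:P} holds automatically if $U$ is dense in $X$.

\begin{proof}
We use the local description of the normal bundle of a nodal curve in \cite[Lemma 2.6]{GHS}. The restriction $N_I:=N_{\Gamma_I}|_\Gamma$ is the sheaf of rational sections of $N_\Gamma$ that have at most a simple pole at each $p_j$, in the direction of $E_j$. The map to $T^1_{p_j}$ takes the polar part at $p_j$. Likewise, $N_{\Gamma_I}|_{E_j}$ contains $N_{E_j/\cY}$ with cokernel of finite length.

The bundle $N_{E_j/\cY}$ is an extension of $\cO_{E_j}$ by a quotient of $T_f|_{E_j}$. Hence $H^1(E_j,N_{\Gamma_I}|_{E_j}(-p_j))=0$. It follows that
\begin{equation}\label{E:restrict}
H^0(N_{\Gamma_I}(-\y))\twoheadrightarrow H^0(N_I(-\y))\quad\text{and}\quad H^1(N_{\Gamma_I}(-\y))\cong H^1(N_I(-\y)).
\end{equation}

Part \eqref{teeth1}: since $H^1(N_\Gamma(-\y))=0$, we have $H^1(N_I(-\y))=0$, and the polar parts at the $p_j$ can be prescribed arbitrarily. The condition at the old nodes is already satisfied by sections of $N_\Gamma(-\y)$. We conclude by \eqref{E:restrict}.

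Part \eqref{teeth2}: let $N'$ be the kernel of $N_\Gamma\to\bigoplus_\nu T^1_\nu$, and set $\cF=N'(-\y)$. Over $U$, the sheaf $N'$ is the image of the tangent bundle of $\cY$. So the natural map $T_f|_\Gamma\to N_\Gamma$ factors through $N'$.

\underline{Claim I:} The map $H^1(T_f|_\Gamma(-\y))\to H^1(\cF)$ is surjective.

The cokernel $\cQ$ of $T_f|_\Gamma\to N'$ is supported on the one-dimensional fibers of $\Gamma\to X$, and there it is a quotient of $f^*T_U$. Let $E$ be such a fiber, with its reduced structure. The part of $\cQ$ supported on $E$ is then a quotient of $\cO_{E'}$, where $E'\subset\Gamma$ is a thickening of $E$. Since $\Gamma_U$ is reduced, the kernel of $\cO_{E'}\to\cO_E$ has finite length. Moreover, $E$ contains at most one of the $y_i$. Hence $H^1(\cO_{E'}(-\y))=H^1(\cO_E(-\y))=0$. This gives $H^1(\cQ(-\y))=0$, which proves Claim I.

For a set of teeth $I$, let $\cF_I\supseteq\cF$ be the sheaf obtained by allowing the same poles as in $N_I$.

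\underline{Claim II:} There is a set $I$, disjoint from any given finite set of teeth, with $H^1(\cF_I)=0$.

Let $\omega$ be the dualizing sheaf of $\Gamma$. By Serre duality, $H^1(\cF_I)^\vee$ is the space of those $\lambda\in\Hom(\cF,\omega)$ that vanish on the direction of $E_j$ at $p_j$, for all $j\in I$. Suppose that it contains some $\lambda\neq0$. By Claim I, the induced map $\lambda':T_f|_\Gamma(-\y)\to\omega$ is non-zero.

If $\lambda'$ vanished on $\Gamma_U$, it would factor through $T_f|_Z$ for some $Z$ as in \eqref{E:P}. This is impossible, because $\Hom(T_f|_Z,\omega)=H^1(Z,T_f|_Z)^\vee=0$. Hence, at a general point $p$ of some component of $\Gamma_U$, the map $\lambda'$ is a non-zero linear form on the tangent space to the fiber of $f$. By Lemma \ref{L:veryfree}\eqref{vf2}, there is a tooth at $p$, disjoint from all the previous ones, whose direction is not in the kernel of this form. Adding it to $I$ decreases $h^1(\cF_I)$. Claim II follows by induction.

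Now choose disjoint sets $I_1$ and $I_2$ as in Claim II, and put $I=I_1\cup I_2$. Then $H^1(N_I(-\y))=0$. For each node $\nu$ of $\Gamma_I$, the kernel of $N_I(-\y)\to T^1_\nu$ contains $\cF_{I_1}$ or $\cF_{I_2}$ with cokernel of finite length. So this kernel has no $H^1$, and $H^0(N_I(-\y))\to T^1_\nu$ is surjective. By \eqref{E:restrict}, $\Gamma_I$ is flexible.
\end{proof}

\section{Affine case}

In this section we prove Theorems \ref{T:A}, \ref{T:B} and \ref{T:D}. After enlarging $K$, the first two reduce to the following statement.

\begin{teo}\label{T:affine}
Let $U$ be a smooth quasi-projective $B$-scheme whose generic fiber is a geometrically connected affine curve, and let $f:Y\to U$ be smooth and projective with SRC geometric fibers. Let $u_1,\ldots,u_n\in U(R)$ be pairwise disjoint, and let $y_i\in Y(R)$ lie over $u_i$. Then there is a section $s:U_{\ov R}\to Y_{\ov R}$ with $s(u_i)=y_i$ for all $i$.
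\end{teo}

We are free to enlarge $K$. We may also replace $Y$ by $Y\times\bbP^N$, with any lifts of the $y_i$. Finally, we replace $B$ by the image of $U$, so that $U\to B$ is surjective.

\subsection{A global broken section}

We first put ourselves in the setting of \S\ref{S:broken} at all primes simultaneously.

\begin{prop}\label{P:model}
After the above reductions, there exist:
\begin{itemize}
\item a flat projective $B$-scheme $X$ with smooth generic fiber $C$, containing $U$ as a dense open subscheme;
\item a projective morphism $\ov\cY\to X$ with $\ov\cY_U=Y$, and an open subscheme $\cY\subseteq\ov\cY$ that contains $Y$ and is smooth over $X$ of relative dimension $e\geq3$;
\item a closed subscheme $\Gamma\subset\cY$, flat and proper over $B$, containing the $y_i$.
\end{itemize}
Moreover, $\Gamma\to X$ is an isomorphism outside a finite set $F$ of closed points of $U$, and every geometric fiber of $\Gamma\to B$ is a broken section satisfying \eqref{E:P}.
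\end{prop}

\begin{proof}
We may assume that the fibers of $f$ have dimension at least $3$, and that the regular completion $C$ of $U_K$ is smooth.

\noindent\fbox{Step (i): the generic fiber.}
By Theorem \ref{T:GHS}, $f$ has a section over $U_{\ov K}$. By Lemma \ref{L:smoothen}, it extends to a section of a smooth model over $C_{\ov K}$. For each $i$ such that it misses $y_i$, we attach a smooth rational curve in the fiber over $u_i$ passing through $y_i$ (Lemma \ref{L:veryfree}\eqref{vf1}). This gives a broken section. Proposition \ref{P:teeth}\eqref{teeth2} and Lemma \ref{L:deform} then give a section $s:U_{\ov K}\to Y_{\ov K}$ through all the $y_i$. We enlarge $K$ so that $s$ is defined over $K$.

\noindent\fbox{Step (ii): the part over $U$.}
We apply stable reduction for pointed maps \cite{AO} to the map from $(C,u_1,\ldots,u_n)$ to a projective closure of $Y$ that maps to a projective closure of $U$. After enlarging $K$, this map extends to a flat projective $B$-curve with nodal geometric fibers, and the $u_i$ extend to disjoint sections of its smooth locus.

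Let $\rho:\wt U\to U$ be the part of this curve over $U$. It is a projective birational morphism from a normal surface to a regular one. So it has geometrically connected fibers, and it is an isomorphism outside a finite set $F$ of closed points. Also $R^1\rho_*\cO_{\wt U}=0$, because $\wt U$ is dominated by a sequence of blow-ups of $U$ at closed points. Hence every reduced geometric fiber $E$ of $\rho$ has $H^1(\cO_E)=0$.

We choose an immersion $\wt U\to\bbP^N_B$ and replace $Y$ by $Y\times\bbP^N$, lifting $s$ and the $y_i$ accordingly. Then $\wt U$ is a closed subscheme of $Y$.

\noindent\fbox{Step (iii): the boundary.}
By \cite{Lip}, $U$ is a dense open subscheme of a regular projective $B$-scheme $X$. Let $Z\to X$ be a projective morphism with $Z_U=Y$. After blowing up closed points outside $U$ repeatedly, and pulling back $Z$, we may assume that:
\begin{itemize}
\item $X\setminus U$ has pure codimension one;
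\item $s$ extends to $X^\circ=X\setminus F$;
\item $s^*\Omega_{Z/X}$ modulo torsion is locally free, with dual $\cE$.
\end{itemize}
For the last point, one resolves the rational section of the Grassmannian of rank $e$ quotients of $s^*\Omega_{Z/X}$.

The fibers of $X\to B$ are connected and they all meet $U$. Hence the intersection form is negative definite on the vertical components $\Theta_j$ of $X\setminus U$, see \cite[Thm. 9.1.23]{Liu}. So some combination of the $\Theta_j$ with positive coefficients has negative degree on every $\Theta_j$. We add a large multiple of it to the horizontal components of $X\setminus U$. This gives an effective divisor $D$ with support $X\setminus U$ and $D\cdot\Theta_j<0$ for all $j$.

The horizontal components of $D$ are affine, so $\cO_D(-D)$ is ample. By Serre vanishing we can choose $a$, as large as we like, such that $H^1(D,\cE(-jD)|_D)=0$ for all $j\geq a$. Then
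\begin{equation}\label{E:boundary}
H^1(mD,\cE(-aD)|_{mD})=0\quad\text{for all }m\geq1.
\end{equation}

Let $\ov\cY=Z_a$ be the blow-up of Lemma \ref{L:smoothen}, and let $\cY$ be the locus where it is smooth of relative dimension $e$ over $X$. Let $\Gamma$ be the union of $\wt U$ and $s(X^\circ)$. Its geometric fibers are broken sections by Step (ii). The fibers of $mD\to B$ have dimension at most one, so the group in \eqref{E:boundary} commutes with base change. This gives \eqref{E:P}.
\end{proof}

\subsection{Local points on the Hilbert scheme}

We keep the notation of Proposition \ref{P:model}. Let $\ov H$ be the Hilbert scheme of closed subschemes of $\ov\cY$ over $B$ that contain the $y_i$. It is a disjoint union of projective $B$-schemes. The subschemes contained in $\cY$ form an open subscheme $H\subseteq\ov H$.

By a \emph{comb} we mean a curve over $\ov K$ obtained by attaching finitely many disjoint teeth to the section $\Gamma_{\ov K}$. By Lemma \ref{L:deform}, a flexible comb lies on a unique irreducible component of $\ov H_{\ov K}$.

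\begin{defin}
A point of $\ov H(\ov K)$ is \emph{$v$-regular} if its reduction in $\ov H(k_v)$ is a subscheme with finite fibers over all points of $U_{k_v}$.
\end{defin}

The reduction is the special fiber of the closure of the curve in $\ov\cY_{V_v}$. By Remark \ref{R:top}, the $v$-regular points form a $v$-adically open set.

Let $C_v^\infty\subset C(\ov K)$ be the set of points whose reduction in $X(k_v)$ lies outside $U$. It is $v$-adically open. It is non-empty because $U_K$ is affine, and therefore it is Zariski dense. The special fiber of the closure of a tooth over a point of $C_v^\infty$ lies over $X\setminus U$. Hence
\begin{equation}\label{E:hide}
\text{attaching teeth over points of $C_v^\infty$ preserves $v$-regularity.}
\end{equation}

\begin{lem}\label{L:local}
For every closed point $v\in B$, there is a flexible comb whose component of $\ov H_{\ov K}$ contains a $v$-regular point.
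\end{lem}

\begin{proof}
Write $V=V_v$ and $k=k_v$. By Proposition \ref{P:teeth}\eqref{teeth2}, there are teeth $g_j$, attached at points $p_j$, that make $\Gamma_k$ flexible.

Each $p_j$ is a smooth point of $\Gamma_k$, so it lifts to a section of $\Gamma_V$. Since $H^1(\bbP^1,g_j^*T_f(-1))=0$, each $g_j$ lifts to a morphism from $\bbP^1_V$ to the corresponding fiber of $f$ that sends $0$ to this section. We glue these copies of $\bbP^1_V$ to $\Gamma_V$. The result is a flat proper $V$-curve $\Gamma'$ with a morphism to $\cY_V$. This morphism is a closed immersion, because it is one on the special fiber. The generic fiber $\Gamma'_{\ov K}$ is a comb.

This comb is flexible. Indeed, $H^1(N_{\Gamma'}(-\y))$ vanishes on the special fiber. So it vanishes over $V$, and $H^0(N_{\Gamma'}(-\y))$ commutes with base change. The nodes of $\Gamma'_{\ov K}$ are the gluing sections, along which $T^1$ is a free $V$-module of rank one. The maps from $H^0$ to these modules are surjective by Nakayama's lemma.

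Let $H^{\mathrm{sm}}$ be the smooth locus of $H\to B$. The scheme $H^{\mathrm{sm}}_V$ is normal and has locally finitely many irreducible components, so it is a disjoint union of integral schemes. By Lemma \ref{L:deform}\eqref{def1}, the $V$-point $[\Gamma']$ lies on one of them, say $H'$. By Lemma \ref{L:deform}\eqref{def2}, $H'(k)$ contains a section of $\cY_k\to X_k$. By Hensel's lemma, this point lifts to $H'(V)$. The lift is a $v$-regular point of the irreducible scheme $H'_{\ov K}$.
\end{proof}

\begin{lem}\label{L:hide}
Let $\Gamma'$ be a flexible comb whose component $M'$ contains a $v$-regular point. Let $\Gamma''$ be a comb obtained from $\Gamma'$ by attaching further teeth. Then $\Gamma''$ is flexible, and its component $M''$ contains a $v$-regular point.
\end{lem}

\begin{proof}
The comb $\Gamma''$ is flexible by Proposition \ref{P:teeth}\eqref{teeth1}. Let $m$ be the number of new teeth. Consider the open subset $W\subseteq M'\times C_{\ov K}^m$ of tuples $(x,P_1,\ldots,P_m)$ such that:
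\begin{itemize}
\item $x$ is a smooth point of $H_{\ov K}$;
\item the $P_j$ are distinct points of $U_{\ov K}$, different from the $u_i$;
\item the curve $\Gamma_x$ maps isomorphically to $C_{\ov K}$ over a neighborhood of each $P_j$.
\end{itemize}
Let $\cZ\to W$ parametrize the choice of a tooth for $\Gamma_x$ over each $P_j$. This morphism is smooth, because $H^1(\bbP^1,g^*T_f(-1))=0$ for a tooth $g$. Attaching the teeth defines a morphism $\cZ\to H_{\ov K}$.

The comb $\Gamma''$ comes from a point of $\cZ$. Let $\cZ_0$ be the connected component of this point. It is smooth, hence irreducible. Its image in $H_{\ov K}$ contains the smooth point $[\Gamma'']$, so this image lies in $M''$.

The image of $\cZ_0$ in $M'\times C_{\ov K}^m$ is open and non-empty. The $v$-regular points are Zariski dense in $M'$, and $C_v^\infty$ is Zariski dense in $C_{\ov K}$. So some point of $\cZ_0$ has $x$ $v$-regular and all the $P_j$ in $C_v^\infty$. By \eqref{E:hide}, its image in $M''$ is $v$-regular.
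\end{proof}

\subsection{The global section}

We now combine the local constructions.

\begin{proof}[Proof of Theorem \ref{T:affine}]
We call $v$ \emph{bad} if it lies in the image of the finite set $F$. For each bad $v$, let $\Gamma^v$ be a comb as in Lemma \ref{L:local}. If there is no bad prime, then $\Gamma$ is the required section. So we assume that there is at least one.

\noindent\fbox{Step (i): choice of the component.}
The teeth for $\Gamma_K$ are parametrized by a $K$-scheme $\cT$ that is smooth over $C$. The group $\Aut(\ov K/K)$ permutes the connected components of $\cT_{\ov K}$ with finite orbits. Hence there is a finite list $\cT_1,\ldots,\cT_m$ of such components, with repetitions, having two properties:
\begin{itemize}
\item it is stable under $\Aut(\ov K/K)$, up to order;
\item for each bad $v$, it contains as a sublist the components of the teeth of $\Gamma^v$.
\end{itemize}
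Let $\cC\subset\prod_j\cT_j$ be the open subset where the attaching points are distinct. It is irreducible, and its image in $C^m_{\ov K}$ is open and dense. Let $c:\cC\to H_{\ov K}$ be the morphism that forms the comb.

For each bad $v$, we can complete $\Gamma^v$ to a comb in $c(\cC)$ by attaching further teeth. By Lemma \ref{L:hide}, this comb is flexible, so it is a smooth point of $H_{\ov K}$. It follows that the irreducible set $c(\cC)$ lies in a unique irreducible component $M$ of $\ov H_{\ov K}$, and that $M$ is the component of each completed comb.

The set $c(\cC)$ is stable under $\Aut(\ov K/K)$, and hence so is $M$. Let $M^\circ\subseteq M$ be the open subset of smooth points of $H_{\ov K}$ that parametrize sections. It is non-empty by Lemma \ref{L:deform}. It descends to a smooth geometrically irreducible open subscheme of $H_K$, which we still denote by $M^\circ$.

\noindent\fbox{Step (ii): $M^\circ$ has a $v$-regular point for every $v$.}
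By Remark \ref{R:top}, it is enough to find such a point on $M$. For bad $v$, this is Lemma \ref{L:hide}. For the other primes, $\Gamma_{\ov K}$ is itself $v$-regular. We choose a point of $\cC$ whose attaching points all lie over $C_v^\infty$, and apply \eqref{E:hide}.

\noindent\fbox{Step (iii): conclusion.}
We spread out $M^\circ$ and its universal section. This gives a finite set $\Sigma$ of closed points of $B$, an irreducible separated scheme $\cM$ of finite type that surjects onto $B\setminus\Sigma$ and has generic fiber $M^\circ$, and a section of $\cY\to X$ over $X\times_B\cM$.

For $v\in\Sigma$, Step (ii) and Remark \ref{R:top} give a $v$-regular point of $M^\circ$ defined over a finite Galois extension $L_v$ of $K_v$. Let $\Omega_v\subseteq M^\circ(L_v)$ be the set of points whose reduction has finite fibers over $U$. It is non-empty, open and Galois stable.

Theorem \ref{T:MB} now gives a point $x\in M^\circ(K')$. Let $R'$ be the integral closure of $R$ in $K'$. Let $\Gamma'\subset Y_{R'}$ be the closure of the section of $Y_{K'}\to U_{K'}$ defined by $x$. The morphism $\Gamma'\to U_{R'}$ is proper and birational. It is an isomorphism away from $\Sigma$, and it has finite fibers over $\Sigma$. Since $U_{R'}$ is normal, it is an isomorphism.

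The resulting section sends $u_i$ to $y_i$ over $K'$, hence also over $R'$.
\end{proof}

\begin{rmk}\label{R:fail}
Let $A$ be the ring of functions of a smooth complex affine curve of positive genus, and let $L\in\Pic(A)$ have infinite order. The module $L$ is generated by two elements, so $L=y_1^*\cO(1)$ for some $y_1\in\bbP^1(A)$. Let $y_0\in\bbP^1(\bbC)$, and let $A'$ be a finite normal extension of $A$. Since $\Pic(A'[t])=\Pic(A')$, a morphism $\bbA^1_{A'}\to\bbP^1$ joining $y_0$ to $y_1$ would make $L_{A'}$ trivial. Taking norms, $L$ would be torsion. So the analogue of Theorem \ref{T:B} is false over $A$.
\end{rmk}

\subsection{Triviality of semisimple torsors}

We deduce Theorem \ref{T:D} by the reduction to rank two used in \cite{DS}.

\begin{teo}\label{T:triv}
Let $U$ be a smooth affine $B$-scheme whose generic fiber is a geometrically connected curve, and let $G$ be split semisimple. Then every $G$-torsor on $U_{\ov R}$ is trivial.
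\end{teo}

\begin{proof}
We first prove two facts about $U_{\ov R}$.

\underline{Claim I:} Every vector bundle $P$ of rank two on $U_{\ov R}$ is isomorphic to $\cO\oplus\det P$.

After enlarging $K$, the bundle $P$ is a quotient of $\cO_U^N$. The total space of the kernel is a closed subscheme of $U\times\bbA^N$. It is irreducible and flat over $B$, of relative dimension $N-1$. The closure of its image in $\bbA^N_B$ is therefore irreducible, dominates $B$ and is not everything. Hence it contains no fiber of $\bbA^N_B\to B$. By Theorem \ref{T:MB}, its complement has an $\ov R$-point. This point is a nowhere vanishing section of $P$, and Claim I follows since $U$ is affine.

\underline{Claim II:} The group $\Pic(U_{\ov R})$ is divisible.

At each finite level $U_{R'}$ is regular. So $\Pic(U_{R'})\to\Pic(U_{K'})$ is surjective, and its kernel is generated by components of closed fibers. Such a component becomes divisible by $m$ in any extension whose ramification indices above the corresponding prime are divisible by $m$. Thus $\Pic(U_{\ov R})$ is an extension of $\Pic(U_{\ov K})$ by a divisible group. The group $\Pic(U_{\ov K})$ is a quotient of the group of $\ov K$-points of a Jacobian, so it is divisible too.

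Now let $E$ be a $G$-torsor. It is defined at a finite level, so Theorem \ref{T:affine}, applied to $E/B_G$, shows that it reduces to $B_G$. Since $U$ is affine, it reduces further to $T_G$. So $E$ is induced by a class $\xi\in\Lambda\otimes\Pic(U_{\ov R})$. By Claim II, $\xi$ lifts to the maximal torus of the simply connected cover. We may therefore assume that $G$ is simply connected, so that the simple coroots form a basis of $\Lambda$.

It remains to show that $\xi$ and $\xi+\alpha^\vee\otimes L$ induce isomorphic $G$-torsors, for any class $\xi$, any simple root $\alpha$ and any line bundle $L$. Put $L'=\alpha(\xi)$. The twist by $\xi$ of the subgroup $\SL_2\subseteq G$ attached to $\alpha$ is $\SL(L'\oplus\cO)$. The torsor of isomorphisms between our two $G$-torsors is induced from the torsor of determinant one isomorphisms
$$
L'\oplus\cO\longrightarrow(L'\otimes L)\oplus L^{-1}.
$$
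By Claim I an isomorphism exists, and we can correct its determinant by rescaling the summand $\cO$.
\end{proof}

\section{Projective case}

The aim of this section is to prove Theorem \ref{T:C}. There is now no puncture near which to place the teeth, and we use the irreducibility of spaces of Borel reductions instead.

\begin{teo}\label{T:proj}
Let $X$ be a flat projective $B$-scheme whose generic fiber is a smooth geometrically connected curve, and assume that the smooth locus of $X\to B$ surjects onto $B$. Let $G$ be split reductive and let $E$ be a $G$-torsor on $X$. Then $f:E/B_G\to X$ has a section over $X_{\ov R}$.
\end{teo}

\subsection{Degrees of Borel reductions}

A character $\chi$ of $T_G$ defines a line bundle $\cL_\chi$ on $E/B_G$. We choose the sign so that $\cL_\chi$ is nef on the fibers of $f$ when $\chi$ is dominant. The \emph{degree} of a proper curve in a geometric fiber of $E/B_G\to B$ is the element $d\in\Lambda$ such that $\cL_\chi$ has degree $(\chi,d)$ on it for all $\chi$. It is locally constant in flat families.

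Let $\alpha$ be a simple root, with minimal parabolic subgroup $P_\alpha$. The fibers of $E/B_G\to E/P_\alpha$ are smooth rational curves of degree $\alpha^\vee$. The bundle $T_f$ is globally generated on them, because flag varieties are homogeneous.

\begin{teo}\label{T:Holla}
Let $E$ be a $G$-torsor on a smooth projective connected curve over an algebraically closed field.
\begin{enumerate}[(i)]
\item\label{Holla1} The degrees of any two sections of $E/B_G$ differ by an element of the coroot lattice.
\item\label{Holla2} There is an integer $N$ such that, if $(\alpha,d)\geq N$ for all simple roots $\alpha$, then the scheme of sections of $E/B_G$ of degree $d$ is either empty, or smooth and connected.
\end{enumerate}
\end{teo}

Part \eqref{Holla1} follows from \cite[Thm. 5.8]{Hof}. In part \eqref{Holla2}, the smoothness is in \cite[\S4]{DS} and the connectedness is \cite[Thm. 5.1]{Hol}. The two are combined in this way, with the opposite sign convention, by Fringuelli--Viviani in \cite[\S3.4]{FV}.

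\subsection{Matching the degrees}

Replacing $G$ by $G\times\SL_3$, we may assume that $\dim G/B_G\geq3$. For a closed point $v\in B$, set
$$
\Lambda_v:=\{\deg s\ :\ s\text{ is a section of $f$ over $X_{k_v}$ with }H^1(X_{k_v},s^*T_f)=0\}.
$$
By Lemma \ref{L:deform} and Hensel's lemma, every such $s$ lifts to a section over $X_{V_v}$.

\begin{lem}\label{L:degrees}
The set $\Lambda_v$ is non-empty, and it is stable under adding simple coroots.
\end{lem}

\begin{proof}
Write $k=k_v$. Let $X_0$ be the reduced curve underlying $X_k$, and let $\cI$ be its ideal sheaf.

We first construct a section over $X_0$. Let $X'\to X_0$ be the normalization, $Z\subset X_0$ the conductor subscheme and $Z'$ its preimage. Then $X_0$ is the push-out of $X'$ and $Z$ along $Z'$. Since $f$ is smooth and surjective, it has a section over the Artinian scheme $Z$.

By Theorem \ref{T:GHS}, the torsor $E_{X'}$ reduces to $B_G$. So it is trivial on a dense affine open subset containing $Z'$. In such a trivialization, our section becomes a map $Z'\to G/B_G$. Its image lies in some translate of the big cell, which is an affine space. Hence it extends to the affine open subset, and then to all of $X'$ by properness. The resulting section descends to $X_0$.

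Next, choose a reduced divisor $\Delta$ in the smooth locus of $X_0$ such that $(\cI^j/\cI^{j+1})(\Delta)$ is globally generated for all $j\geq0$. We apply Proposition \ref{P:teeth}\eqref{teeth2} and Lemma \ref{L:deform} over $X_0$, taking for the $y_i$ the values of our section on $\Delta$. This gives a section $s$ with $H^1(X_0,s^*T_f(-\Delta))=0$. It follows that
$$
H^1(X_0,s^*T_f\otimes\cI^j/\cI^{j+1})=0\quad\text{for all }j\geq0.
$$
These groups contain the obstructions to extending $s$ over the successive thickenings of $X_0$. So $s$ extends to $X_k$, and the same vanishing gives $H^1(X_k,s^*T_f)=0$. Thus $\Lambda_v\neq\emptyset$.

Finally, let $s$ be any section as in the definition of $\Lambda_v$, and let $\alpha$ be a simple root. Let $x$ be a smooth point of $X_k$. The fiber of $E/B_G\to E/P_\alpha$ through $s(x)$ is a tooth for $s$. By Proposition \ref{P:teeth}\eqref{teeth1} and Lemma \ref{L:deform}, applied with $n=0$, we get $\deg s+\alpha^\vee\in\Lambda_v$.
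\end{proof}

\begin{proof}[Proof of Theorem \ref{T:proj}]
Choose a prime $v_0$ and an element $d_0\in\Lambda_{v_0}$. Lifting a corresponding section, we get a section $s$ over $X_{\ov K}$ of degree $d_0$ with $H^1(s^*T_f)=0$. By spreading out $s$, we see that $d_0\in\Lambda_v$ for all $v$ outside a finite set. For each $v$ in this finite set, choose $d_v\in\Lambda_v$. It is the degree of a section over $X_{\ov K}$, so $d_0-d_v$ lies in the coroot lattice by Theorem \ref{T:Holla}\eqref{Holla1}.

Let $2\rho^\vee$ be the sum of the positive coroots, and put $d=d_0+m\cdot2\rho^\vee$ with $m\gg0$. Then $d-d_0$ and all the $d-d_v$ are sums of simple coroots. By Lemma \ref{L:degrees}, $d\in\Lambda_v$ for every $v$. Moreover, $(\alpha,d)=(\alpha,d_0)+2m$ for every simple root $\alpha$, so Theorem \ref{T:Holla}\eqref{Holla2} applies to $E_{\ov K}$ and $d$.

The sections of $f$ of degree $d$ are parametrized by a quasi-projective $B$-scheme, since $d$ determines their Hilbert polynomial. Its generic fiber is smooth and geometrically irreducible, and it has a $V_v$-point for every $v$. Hence the closure $\cM$ of the generic fiber surjects onto $B$. Theorem \ref{T:MB}, with $\Sigma=\emptyset$, gives a point of $\cM(\ov R)$, which is the required section.
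\end{proof}

\begin{thebibliography}{KMM92}

\bibitem[AO01]{AO} D. Abramovich and F. Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, in: Advances in algebraic geometry motivated by physics, Contemp. Math. 276, Amer. Math. Soc., 2001, 89--100.

\bibitem[BF19]{BF} P. Belkale and N. Fakhruddin, \emph{Triviality properties of principal bundles on singular curves}, Algebr. Geom. 6 (2019), 234--259.

\bibitem[BS26]{BS} M. Bruneaux and F. Scavia, \emph{Comb smoothing and local triviality of homogeneous spaces over a relative curve}, preprint, arXiv:2607.02014.

\bibitem[dJS03]{dJS} A. J. de Jong and J. Starr, \emph{Every rationally connected variety over the function field of a curve has a rational point}, Amer. J. Math. 125 (2003), 567--580.

\bibitem[DS95]{DS} V. G. Drinfeld and C. Simpson, \emph{$B$-structures on $G$-bundles and local triviality}, Math. Res. Lett. 2 (1995), 823--829.

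\bibitem[FV20]{FV} R. Fringuelli and F. Viviani, \emph{The Picard group of the universal moduli stack of principal bundles on pointed smooth curves}, arXiv preprint, 2020.

\bibitem[GHS03]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003), 57--67.

\bibitem[GPS21]{GPS} P. Gille, R. Parimala and V. Suresh, \emph{Local triviality for $G$-torsors}, Math. Ann. 380 (2021), 539--567.

\bibitem[Han78]{Han} C. C. Hanna, \emph{Subbundles of vector bundles on the projective line}, J. Algebra 52 (1978), 322--327.

\bibitem[Hei10]{Hei} J. Heinloth, \emph{Uniformization of $\mathcal G$-bundles}, Math. Ann. 347 (2010), 499--528.

\bibitem[Hof10]{Hof} N. Hoffmann, \emph{On moduli stacks of $G$-bundles over a curve}, in: Affine flag manifolds and principal bundles, Birkh\"auser, 2010, 155--163.

\bibitem[Hol02]{Hol} Y. I. Holla, \emph{Parabolic reductions of principal bundles}, preprint, arXiv:math/0204219.

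\bibitem[HT06]{HT} B. Hassett and Y. Tschinkel, \emph{Weak approximation over function fields}, Invent. Math. 163 (2006), 171--190.

\bibitem[KMM92]{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, \emph{Rationally connected varieties}, J. Algebraic Geom. 1 (1992), 429--448.

\bibitem[Kol96]{Ko96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3) 32, Springer, 1996.

\bibitem[Kol04]{Ko04} J. Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. 40 (2004), 689--708.

\bibitem[Lip78]{Lip} J. Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. (2) 107 (1978), 151--207.

\bibitem[Liu02]{Liu} Q. Liu, \emph{Algebraic geometry and arithmetic curves}, Oxford Univ. Press, 2002.

\bibitem[MB89]{MB} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem I, II}, Ann. Sci. \'Ecole Norm. Sup. (4) 22 (1989), 161--179 and 181--194.

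\bibitem[Rum86]{Rum} R. Rumely, \emph{Arithmetic over the ring of all algebraic integers}, J. Reine Angew. Math. 368 (1986), 127--133.

\end{thebibliography}

\end{document}
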